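\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{exa}{Example}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbS}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbf M}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\FillRad}{FillRad}

\numberwithin{equation}{section}

\begin{document}

\title[Hodge spectrum, volume and injectivity radius]{Curvature-free
control of the spectrum of differential forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
All positive eigenvalues of the Hodge Laplacian of a closed oriented
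Riemannian manifold are bounded above in terms of the volume and the
injectivity radius, with the growth rate of Weyl's law and without any
assumption on the curvature. Similar bounds are obtained in terms of
the filling radius, of the systole of an essential manifold and, with
an optimal exponent, of the isoperimetric ratio of a Euclidean
hypersurface.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed oriented Riemannian manifold of dimension $n\ge2$
and volume $|M|$. For $0\le p\le n-1$, the Hodge Laplacian acting on
coexact $p$-forms has a sequence of eigenvalues
$$
0<\lambda_{1,p}(M)\le\lambda_{2,p}(M)\le\cdots\nearrow\infty .
$$
The positive spectrum on all $p$-forms is the union of the sequences
of degrees $p$ and $p-1$. The degrees $0$ and $n-1$ both give the
positive spectrum on functions, about which a great deal is known. The
geometric meaning of the other sequences is much less well understood.

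\medskip
The volume alone does not bound these eigenvalues from above. This was
shown by Colbois and Dodziuk \cite{CD} for functions when $n\ge3$, and
by Gentile and Pagliara \cite{GP} for forms when $n\ge4$, in answer to
a question of Tanno. For functions, Berger \cite{Be} discovered that
no curvature bound is needed once the injectivity radius is taken into
account: he proved $\lambda_{1,0}(M)\le C_n|M|/\inj(M)^{n+2}$ for
manifolds with a free isometric involution. Croke \cite{Cr} then
obtained, for every closed manifold,
\begin{equation}\label{croke}
\lambda_{1,0}(M)\le C_n\frac{|M|^2}{\conv(M)^{2n+2}},
\end{equation}
where $\conv(M)\le\frac12\inj(M)$ is the convexity radius. See Kokarev
\cite{Ko} for higher eigenvalues under an upper curvature bound.

\medskip
For $1\le p\le n-2$, the general intrinsic upper bounds that we know
of all involve curvature. Dodziuk \cite{Do} and Mantuano \cite{Ma}
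assume bounded sectional curvature and a lower bound on the
injectivity radius. Lott \cite{Lo} works under a lower bound on the
sectional curvature (see also \cite{Al26}), and Bhattacharya and Maity
\cite{BM} under lower bounds on the Ricci curvature and the
injectivity radius. The difficulty is that the coexact part of a test
form is defined nonlocally, and that one needs a lower bound on its
norm. To our knowledge, it has remained open whether $\lambda_{1,p}$
is bounded by any function of the dimension, the volume and the
injectivity radius.

\medskip
We answer this question by showing that Croke's inequality holds in
every degree, with the injectivity radius in place of the convexity
radius, and for the whole spectrum. Throughout the paper, $C_n$, $C$
and $c$ denote positive constants which depend only on $n$ and may
change from line to line.

\begin{thm}\label{thm-inj}
Let $M$ be a closed connected oriented Riemannian manifold of
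dimension $n\ge2$. For all $0\le p\le n-1$ and $k\ge1$,
\begin{equation}\label{ineq-inj}
\lambda_{k,p}(M)\le C_n\frac{|M|^2}{\inj(M)^{2n+2}}\,k^{2/n}.
\end{equation}
\end{thm}

Weyl's law shows that the exponent of $k$ cannot be lowered. Harmonic
forms are not counted by the index $k$, so the estimate is not
weakened when the Betti numbers are large.

\medskip
The injectivity radius can be destroyed by a change of metric in an
arbitrarily small ball. At the price of a logarithm, it can be
replaced by a much more stable invariant. Embed $M$ in $L^\infty(M)$
by $x\mapsto d(x,\cdot)$. Gromov's filling radius $\FillRad(M)$ is the
infimum of the $t>0$ for which the fundamental class $[M]$ vanishes in
the integral homology of the $t$-neighborhood of $M$ \cite{Gr}.

\begin{thm}\label{thm-fill}
Let $M$ be as in Theorem \ref{thm-inj} and let $\rho=\FillRad(M)$. For
all $0\le p\le n-1$ and $k\ge1$,
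\begin{equation}\label{ineq-fill}
\lambda_{k,p}(M)\le C_n\frac{|M|^2}{\rho^{2n+2}}
\log^{2n+2}\Big(2+\frac{|M|}{\rho^n}\Big)\,k^{2/n}.
\end{equation}
\end{thm}

The manifold $M$ is called essential if $[M]$ has a nonzero image in
$H_n(\pi_1(M);\Z)$. This is the case of all aspherical manifolds. The
length $\sys(M)$ of a shortest noncontractible loop is then at most
$6\FillRad(M)$ by \cite[1.2.B]{Gr}, and we get the following.

\begin{cor}\label{cor-sys}
If $M$ is essential, then \eqref{ineq-fill} holds with $\rho=\sys(M)$.
In particular, each $\lambda_{k,p}$ is bounded on the set of metrics
of volume one whose systole is at least a given positive number.
\end{cor}

Our last result is extrinsic. If a hypersurface $\Sigma$ bounds a
domain $\Omega\subset\R^{n+1}$, set
$I(\Omega)=|\Sigma|/|\Omega|^{n/(n+1)}$. Reilly \cite{Re} and Chavel
\cite{Ch} bounded $\lambda_{1,0}(\Sigma)|\Sigma|^{2/n}$ by a multiple
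of $I(\Omega)^{2+2/n}$. Colbois, El Soufi and Girouard \cite{CEG}
proved that
$\lambda_{k,0}(\Sigma)|\Sigma|^{2/n}\le C_nI(\Omega)^{1+2/n}k^{2/n}$.
For forms, Savo \cite{Sa} estimated the first eigenvalue by curvature
integrals.

\begin{thm}\label{thm-hyp}
Let $\Omega\subset\R^{n+1}$ be a bounded domain with smooth boundary
$\Sigma$. For all $0\le p\le n-1$ and $k\ge1$,
\begin{equation}\label{ineq-hyp}
\lambda_{k,p}(\Sigma)|\Sigma|^{2/n}\le C_nI(\Omega)^{2+2/n}k^{2/n}.
\end{equation}
\end{thm}

In contrast with the case of functions, the exponent $2+2/n$ is
optimal for every $1\le p\le n-2$ (Example \ref{tube}). We do not know
the optimal dependence on the volume in \eqref{ineq-inj} and
\eqref{ineq-fill}.

\medskip
The three theorems follow from a single estimate (Theorem
\ref{thm-general}), which bounds the spectrum in terms of the volume
enclosed by a $1$-Lipschitz image of $M$ in $\R^{n+1}$. For the
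intrinsic results, such an image is produced in Section
\ref{sec-maps} from a randomly colored Voronoi decomposition.

\section{Eigenvalues and winding numbers: a general estimate}
\label{sec-general}

We write $m=n+1$. Let $P$ be a Lipschitz singular $n$-cycle with
integer coefficients in a metric space $X$, let $K$ be the union of
the images of its simplices, and let $F:X\to\R^m$ be Lipschitz. The
compact set $F(K)$ has Lebesgue measure zero. For $y\notin F(K)$, the
\emph{winding number} $w_{F,P}(y)$ is the class of $F_*P$ in
$H_n(\R^m\setminus\{y\})=\Z$. It is the multiplicity of the cone over
$F_*P$. Hence it is integrable, has bounded support, and satisfies
\begin{equation}\label{stokes}
\int_{F_*P}\zeta=\int_{\R^m}w_{F,P}\,d\zeta
\end{equation}
for every smooth $n$-form $\zeta$. When $P$ is a fundamental cycle of
$X=M$, we write $w_F$ and define
$$
W(F)=\sup_{t>0}\ t\,\big|\{y\in\R^m:|w_F(y)|\ge t\}\big| .
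$$

\begin{thm}\label{thm-general}
Let $M$ be a closed oriented Riemannian manifold of dimension $n\ge2$,
not necessarily connected, and let $F:M\to\R^{n+1}$ be $1$-Lipschitz
with $W(F)>0$. For all $0\le p\le n-1$ and $k\ge1$,
$$
\lambda_{k,p}(M)\le C_n\Big(\frac{|M|}{W(F)}\Big)^2k^{2/n}.
$$
\end{thm}

Our test forms come in pairs. The second form of a pair serves to
bound the coexact part of the first one from below. We denote the
$L^2$ norm on $M$ by $\|\cdot\|$.

\begin{lemma}\label{pairs}
Let $U_1,\dots,U_k$ be disjoint open subsets of $M$. For each $i$, let
$\omega_i$ and $\eta_i$ be smooth forms of degrees $p$ and $n-p-1$,
supported in $U_i$, such that
$$
0<\|d\omega_i\|\,\|d\eta_i\|\le L\,\Big|\int_M\omega_i\wedge d\eta_i\Big| .
$$
Then $\lambda_{k,p}(M)\le L^2$.
\end{lemma}

\begin{proof}
Normalize so that $\|d\omega_i\|=\|d\eta_i\|=1$ and
$\int_M\omega_i\wedge d\eta_i\ge1/L$. For $a\in\R^k$, set
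$\omega=\sum a_i\omega_i$ and $\eta=\sum a_i\eta_i$, and let $\theta$
be the coexact part of $\omega$. Then $\|d\theta\|=\|d\eta\|=|a|$.
Since $\omega-\theta$ is closed, Stokes' formula gives
$$
\|\theta\|\,|a|\ge\int_M\theta\wedge d\eta=\int_M\omega\wedge d\eta
\ge|a|^2/L .
$$
The forms $\theta$ thus make up a $k$-dimensional space of coexact
forms on which $\|d\theta\|\le L\|\theta\|$. The min-max principle
concludes the proof.
\end{proof}

All cubes below are open with sides parallel to the axes, and $jQ$ is
the concentric cube $j$ times as large as $Q$. Given
$w\in L^1(\R^m)$, set
$$
a(Q)=\sup\Big\{\Big|\int w\,\partial_if\Big|\ :\
f\in C_c^\infty(5Q),\ |\nabla f|\le1,\ 1\le i\le m\Big\}.
$$
The next lemma, which is of the same nature as Allard's strong
constancy lemma \cite{Al}, says that $a(Q)$ controls the oscillation
of $w$. Its proof is postponed to Section \ref{sec-lemmas}.

\begin{lemma}\label{osc}
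For each cube $Q$ there is a number $w_Q$ such that, for all $s>0$,
$$
\big|\{y\in3Q:|w(y)-w_Q|>s\}\big|\le C\,a(Q)/s .
$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm-general}]
The map $F$ is a uniform limit of smooth $2$-Lipschitz maps $F_j$.
Outside $F(M)$, $w_{F_j}(y)=w_F(y)$ for large $j$, so that
$\liminf W(F_j)\ge W(F)$ by Fatou's lemma. As
$W(F_j/2)=2^{-m}W(F_j)$, we may assume that $F$ is smooth.

Write $w=w_F$, and fix $t>0$ such that $E=\{|w|\ge t\}$ has measure
$v>0$. It suffices to prove
\begin{equation}\label{goal}
\lambda_{k,p}(M)^{1/2}\le C\frac{|M|}{tv}\,k^{1/n}.
\end{equation}
Consider a grid of cubes of side
$$
r=\delta\,v^{1/m}k^{-1/n},
$$
where $\delta\in(0,1]$ will be chosen in Step 2. For each cube of the
grid, set $b(Q)=\min\{a(Q),tr^m\}$. Since $w$ has bounded support,
$b(Q)$ and $w_Q$ vanish for all but finitely many cubes.

\medskip
\noindent\textbf{Step 1}\\
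We claim that
\begin{equation}\label{total}
B:=\sum_Qb(Q)\ge c\,t\,r\,v^{n/m}.
\end{equation}
As in the treatment of functions in \cite{CEG}, it is the
isoperimetric inequality which ensures that the hypersurface is spread
over many sites.

If $Q$ and $Q'$ share a face, then $Q\subset3Q\cap3Q'$. For
$s>C(a(Q)+a(Q'))r^{-m}$, the two exceptional sets of Lemma \ref{osc}
do not cover $Q$, so $|w_Q-w_{Q'}|\le2s$. Therefore the numbers
$u_Q=\min\{|w_Q|,t/2\}$ satisfy
\begin{equation}\label{adjacent}
|u_Q-u_{Q'}|\le C\big(b(Q)+b(Q')\big)r^{-m}.
\end{equation}
Let $\mathcal S$ be the set of cubes with $u_Q=t/2$. For
$Q\notin\mathcal S$ we have $|w-w_Q|>t/2$ on $E$. Lemma \ref{osc} and
the trivial bound $|E\cap Q|\le r^m$ then give
$|E\cap Q|\le Cb(Q)/t$. If these cubes contain at least half of the
measure of $E$, we get $B\ge ctv$, and \eqref{total} follows because
$r\le v^{1/m}$.

Otherwise, the cubes of $\mathcal S$ have total volume at least $v/2$.
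For $0<s<t/2$, the union of the cubes with $u_Q>s$ is bounded and
contains them. By the isoperimetric inequality, at least
$c\,v^{n/m}r^{-n}$ faces separate this union from the other cubes.
Integration in $s$ yields
$$
\sum_{Q,Q'\text{ adjacent}}|u_Q-u_{Q'}|\ge c\,t\,v^{n/m}r^{-n}.
$$
Together with \eqref{adjacent}, this proves \eqref{total}.

\medskip
\noindent\textbf{Step 2}\\
Let $\mu$ be the image under $F$ of the Riemannian measure of $M$. We
find $k$ cubes $Q$ for which the cubes $7Q$ are disjoint, $a(Q)>0$,
and
\begin{equation}\label{ratio}
\frac{\mu(7Q)}{a(Q)}\le C\frac{|M|}{tv}\,k^{1/n}.
\end{equation}

Call $Q$ good if $b(Q)>0$ and $\mu(7Q)\le2\cdot7^m|M|\,b(Q)/B$. Since
$\sum_Q\mu(7Q)\le7^m|M|$, the other cubes contribute at most $B/2$ to
the sum \eqref{total}. The number of good cubes is therefore at least
$$
\frac{B}{2tr^m}\ge c\,v^{n/m}r^{-n}=c\,\delta^{-n}k .
$$
Fix $\delta=\delta(n)$ so that this is at least $7^mk$. Then $k$ of
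the good cubes have the same grid coordinates modulo $7$, and their
dilates $7Q$ are disjoint. They satisfy
$\mu(7Q)/a(Q)\le C|M|/B$, which gives \eqref{ratio} by \eqref{total}.

\medskip
\noindent\textbf{Step 3}\\
Let $Q$ be one of these $k$ cubes. Choose $f\in C_c^\infty(5Q)$ with
$|\nabla f|\le1$, and label the coordinates $y_0,\dots,y_n$, with
origin at the center of $Q$, so that
$|\int w\,\partial_0f|\ge a(Q)/2$. Let $\chi\in C_c^\infty(7Q)$ be
equal to $1$ on $5Q$, with $0\le\chi\le1$ and $|\nabla\chi|\le C/r$.
Set
$$
\tilde\omega=f\,dy_1\wedge\dots\wedge dy_p,\qquad
\tilde\eta=\chi\,y_{p+1}\,dy_{p+2}\wedge\dots\wedge dy_n ,
$$
empty products being equal to $1$. The differentials of these forms
are bounded by $C$, and
$$
d(\tilde\omega\wedge d\tilde\eta)=\partial_0f\,dy_0\wedge\dots\wedge dy_n .
$$
The forms $\omega=F^*\tilde\omega$ and $\eta=F^*\tilde\eta$ are
supported in $F^{-1}(7Q)$. Since $F$ is $1$-Lipschitz, and by
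\eqref{stokes},
$$
\|d\omega\|\,\|d\eta\|\le C\mu(7Q),\qquad
\Big|\int_M\omega\wedge d\eta\Big|\ge a(Q)/2>0 .
$$
Lemma \ref{pairs} and \eqref{ratio} now give \eqref{goal}.
\end{proof}

\section{Lipschitz maps enclosing a definite volume}\label{sec-maps}

Let $X$, $P$ and $K$ be as at the beginning of Section
\ref{sec-general}. Suppose that the closed balls of radius $s$
centered at $x_1,\dots,x_N\in X$ cover $K$. Let $\mathcal N$ be the
simplicial complex whose simplices are the sets of at most $n+1$
indices $i$ for which the open balls $B(x_i,3s)$ have a common point
in $K$.

We call a continuous map $\Phi:K\to\mathcal N$ \emph{admissible} if,
for each $i$, its $i$-th barycentric coordinate $\phi_i$ vanishes
outside $B(x_i,3s)$. As $\dim\mathcal N\le n$, the class
$\Phi_*[P]\in H_n(\mathcal N;\Z)$ is represented by a unique
simplicial cycle.

\begin{prop}\label{random}
Let $J\ge1$. Assume that, for every admissible map $\Phi$, the cycle
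$\Phi_*[P]$ has at least $J$ nonzero coefficients. Then there is a
$1$-Lipschitz map $F:X\to\R^{n+1}$ such that
$$
\big|\{y:|w_{F,P}(y)|\ge c\sqrt J\}\big|
\ge c\Big(\frac{s}{\log4N}\Big)^{n+1}.
$$
\end{prop}

The proof uses Voronoi cells with random exponential weights, a device
known from graph partitioning \cite{BNS,MPX}. It also uses the
following case of hypercontractivity \cite[Theorem 10.21]{OD}.
Consider finitely many independent random variables with finitely many
values, each value having probability at least $q$. If $Y$ is a sum of
functions, each depending on at most $m$ of these variables, then
\begin{equation}\label{hyper}
\E Y^4\le C(m,q)\,(\E Y^2)^2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{random}]
Set $\beta=2s^{-1}\log4N$. Let $E_{i,\ell}$, for $1\le i\le N$ and
$0\le\ell\le m$, be independent exponential random variables of mean
one. Define
$$
G_\ell(x)=\min_i\big(d(x,x_i)+\beta^{-1}\log E_{i,\ell}\big),\qquad
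G=(G_1-G_0,\dots,G_m-G_0).
$$
The map $G:X\to\R^m$ is $2\sqrt m$-Lipschitz. Fix
$y=(y_1,\dots,y_m)\in[0,1/\beta]^m$. We shall prove that
\begin{equation}\label{prob}
\mathbb P\big(y\notin G(K)\text{ and }|w_{G,P}(y)|\ge c\sqrt J\big)\ge c .
\end{equation}
The condition in \eqref{prob} defines an open set in the variables
$(E_{i,\ell},y)$. By Fubini's theorem, some realization of $G$ then
has $|w_{G,P}|\ge c\sqrt J$ on a set of measure at least
$c\beta^{-m}$, and $F=G/(2\sqrt m)$ is the required map.

\medskip
\noindent\textbf{Step 1}\\
We separate the randomness into weights and colors. Put $y_0=0$ and
$\kappa=\sum_{\ell=0}^me^{\beta y_\ell}$. Let
$$
T_i=\min_{0\le\ell\le m}e^{-\beta y_\ell}E_{i,\ell},
$$
and let the color $\ell(i)$ be the almost surely unique index at which
this minimum is attained. The minimum of independent exponential
variables is independent of the index attaining it. Thus the $2N$
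variables $T_i$, $\ell(i)$ are independent, $\kappa T_i$ is
exponential of mean one, and
$$
q_\ell:=\mathbb P(\ell(i)=\ell)=\frac{e^{\beta y_\ell}}{\kappa}
\ge\frac1{e(m+1)}.
$$
Set $g_i(x)=d(x,x_i)+\beta^{-1}\log T_i$ and $g=\min_ig_i$. These
functions do not depend on the colors.

\medskip
\noindent\textbf{Step 2}\\
We construct a cycle from the weights. With probability at least
$1-N(\frac1{4N}+e^{-4N})\ge\frac12$, all the numbers $\kappa T_i$ lie
in $[\frac1{4N},4N]$, so that
\begin{equation}\label{shifts}
\beta^{-1}|\log T_i-\log T_j|\le s\quad\text{for all }i,j.
\end{equation}
Moreover, almost surely there is no point of $K$ at which $n+2$ of the
functions $g_i$ coincide. Indeed, for distinct indices
$i_0,\dots,i_m$, the image of $K$ under the Lipschitz map
$x\mapsto(d(x,x_{i_j})-d(x,x_{i_0}))_{1\le j\le m}$ is a null set of
$\R^m$, while the random vector
$\beta^{-1}(\log T_{i_0}-\log T_{i_j})_{1\le j\le m}$ has a density.

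From now on, we condition on weights $(T_i)$ with these two
properties. By compactness, for all small $\varepsilon\in(0,s]$ and
all $x\in K$, at most $n+1$ indices satisfy
$g_i(x)<g(x)+\varepsilon$. By \eqref{shifts}, each of them satisfies
$d(x,x_i)<3s$. Hence
$$
\phi_i=\frac{(\varepsilon+g-g_i)_+}{\sum_j(\varepsilon+g-g_j)_+}
$$
defines an admissible map $\Phi$. It depends continuously on
$\varepsilon$, so the cycle $z=\sum_\sigma z_\sigma\sigma=\Phi_*[P]$
depends only on the weights. By assumption,
$\sum_\sigma z_\sigma^2\ge J$.

\medskip
\noindent\textbf{Step 3}\\
Let $e_0=0$, let $e_1,\dots,e_m$ be the standard basis of $\R^m$, and
set $\bar e=\sum q_\ell e_\ell$ and $\xi_i=e_{\ell(i)}-\bar e$. We
show that $y\notin G(K)$ and that $w_{G,P}(y)=\pm Y$, where
\begin{equation}\label{formula}
Y=\sum_{\sigma=[i_0,\dots,i_n]}z_\sigma\det(\xi_{i_0},\dots,\xi_{i_n}).
\end{equation}

Let $\Xi:\mathcal N\to\R^m$ be affine on simplices with
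$\Xi(i)=\xi_i$. A simplex of $\mathcal N$ misses at least one of the
$n+2$ colors. So $\Xi$ takes its values in the boundary of the simplex
with vertices $e_\ell-\bar e$, which has volume $1/m!$ and contains
$0$ in its interior. The winding number of $\Xi_*z$ is constant inside
this simplex and zero outside. Its integral is the signed volume of
the cone over $\Xi_*z$ with apex $0$, namely $Y/m!$. Therefore
$w_{\Xi,z}(0)=Y$.

Now let $H_\ell=G_\ell-y_\ell-g\ge0$. We have $H_\ell(x)=0$ exactly
when $g_i(x)=g(x)$ for some $i$ of color $\ell$. By Step 2, the
functions $H_\ell$ have no common zero in $K$, so
$h=\min_K\sum_\ell q_\ell H_\ell$ is positive. Take $\varepsilon<h$,
which does not change $z$, and set $\pi_\ell=\sum_{\ell(i)=\ell}\phi_i$.
If $\pi_\ell(x)>0$, then $H_\ell(x)<\varepsilon$. The coordinates of
$G-y$ are $H_\ell-H_0$ and those of $\Xi\circ\Phi$ are
$\pi_\ell-q_\ell$, for $1\le\ell\le m$. Hence, on $K$,
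$$
\langle G-y,\Xi\circ\Phi\rangle=\sum_{\ell=0}^m(\pi_\ell-q_\ell)H_\ell
\le\varepsilon-h<0 .
$$
The linear homotopy from $G-y$ to $-\Xi\circ\Phi$ thus avoids the
origin, which proves the claim.

\medskip
\noindent\textbf{Step 4}\\
It remains to average over the colors. The vectors $\xi_i$ are
independent and centered, and their covariance matrix has determinant
$q_0q_1\cdots q_m$. Two distinct terms of \eqref{formula} are
orthogonal, since one of them is linear in a vector $\xi_i$ which does
not occur in the other. Consequently,
$$
\E Y^2=m!\,q_0q_1\cdots q_m\sum_\sigma z_\sigma^2\ge cJ .
$$
The Paley--Zygmund inequality and \eqref{hyper} give
$$
\mathbb P\Big(Y^2\ge\frac12\E Y^2\Big)\ge\frac{(\E Y^2)^2}{4\,\E Y^4}\ge c .
$$
As the weights retained in Step 2 have probability at least $1/2$,
this proves \eqref{prob}.
\end{proof}

\section{Proof of Theorems \ref{thm-inj}, \ref{thm-fill} and
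\ref{thm-hyp}, and an example}\label{sec-proofs}

\begin{proof}[Proof of Theorem \ref{thm-inj}]
Let $R=\inj(M)$. By Theorem \ref{thm-general}, it suffices to find a
$1$-Lipschitz map $F$ with $W(F)\ge cR^{n+1}$. Set $A=12n+4$ and
$s_j=A^{-j}R$ for $j\ge0$. Let $N_j$ be the least number of closed
balls of radius $s_j$ needed to cover $M$.

Fix $j\ge1$ and such a cover, with $s=s_j$, and let $\mathcal N$ be
the corresponding complex. We define a continuous map
$\Psi:\mathcal N\to M$ with $\Psi(i)=x_i$ by induction on skeleta, so
that the image of an $l$-simplex lies within distance $12ls$ of the
image of each of its vertices. The centers belonging to one simplex
are less than $6s$ apart. So the boundary of an $l$-simplex is already
mapped into the closed ball of radius $12(l-1)s+6s<R$ about one of
these centers. This ball is contractible, and we extend $\Psi$ inside
it. The required bound follows from the triangle inequality.

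If $\Phi$ is admissible, then $\Psi\circ\Phi$ moves each point by at
most $(12n+3)s<R$. It is therefore homotopic to the identity along
minimizing geodesics. Hence $\Psi$ maps the support of the cycle
$\Phi_*[M]$ onto $M$. The image of each simplex lies in a ball of
radius $12ns_j\le s_{j-1}$, so this cycle has at least $N_{j-1}$
nonzero coefficients. Proposition \ref{random} provides a
$1$-Lipschitz map $F_j$ with
\begin{equation}\label{Fj}
W(F_j)\ge c\sqrt{N_{j-1}}\Big(\frac{A^{-j}R}{\log4N_j}\Big)^{n+1}.
\end{equation}

It remains to choose the scale. We claim that there are
$\Lambda=\Lambda(n)$ and $j\ge1$ with
\begin{equation}\label{scale}
\log4N_j\le\Lambda A^{-j}N_{j-1}^{1/(2n+2)}.
\end{equation}
Choose $L=L(n)\ge1$ so that
$e^{x/(4n+4)}\ge x^{\log_2A}(x+\log4)$ for all $x\ge L$, and set
$\Lambda=A(2L+\log4)$. Suppose that \eqref{scale} fails for all
$j\ge1$. Since $N_0\ge1$, we have $\log N_1\ge2L$. If
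$\log N_{j-1}\ge2^{j-1}L$, then the choice of $L$, with $x=2^jL$,
gives
$$
\log4N_j>A^{-j}e^{x/(4n+4)}\ge2^jL+\log4 .
$$
So $\log N_j\ge2^jL$ for all $j\ge1$. This is impossible, because
$N_j=O(A^{nj})$ as $j\to\infty$ on a compact $n$-manifold.

For an index $j$ satisfying \eqref{scale}, inequality \eqref{Fj} reads
$W(F_j)\ge c(R/\Lambda)^{n+1}$.
\end{proof}

The volume and the filling radius do not control covering numbers,
since $M$ may have long thin parts. To discard these, we use integral
currents in $\ell^\infty_D=(\R^D,\|\cdot\|_\infty)$, with the mass
$\M$ of Ambrosio and Kirchheim \cite{AK}. This mass is not increased
by $1$-Lipschitz maps, and it is the usual one in a Riemannian
manifold. The following lemma is a variant of the thick-thin
decompositions of Gromov \cite{Gr} and Wenger \cite{We,We2}. It is
proved in Section \ref{sec-lemmas}. Its constants do not depend on $D$.

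\begin{lemma}\label{thin}
Let $T\ne0$ be a compactly supported integral $n$-cycle in
$\ell^\infty_D$, with $n\ge2$ and $\M(T)\le V$. For every $\tau>0$,
one can write $T=P+\partial S$, where $P$ is a polyhedral cycle with
integer coefficients and $S$ is an integral current, in such a way
that
\begin{itemize}
\item[a)] $\M(S)\le2\tau V$,
\item[b)] $\spt P$ is covered by at most $CV/\tau^n$ closed balls of
radius $3\tau$,
\item[c)] $\spt P$ and $\spt S$ lie within distance
$\tau+C(\tau V)^{1/(n+1)}$ of $\spt T$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm-fill}]
Rescale so that $\rho=1$, and set $V=|M|$. Let $p_1,\dots,p_D$ be a
$\frac18$-dense subset of $M$, and consider the $1$-Lipschitz map
$$
\iota:M\to\ell^\infty_D,\qquad\iota(x)=(d(x,p_1),\dots,d(x,p_D)).
$$
Let $U$ be the open $\frac12$-neighborhood of $\iota(M)$. Then
$\iota_*[M]\ne0$ in $H_n(U;\Z)$. Indeed,
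$u\mapsto\min_a(u_a+d(p_a,\cdot))$ is a $1$-Lipschitz map from
$\ell^\infty_D$ to $L^\infty(M)$ which sends $\iota(x)$ within
distance $\frac14$ of $d(x,\cdot)$. A filling in $U$, completed by a
linear homotopy, would therefore give $\rho\le\frac34$.

Apply Lemma \ref{thin} to $T=\iota_\#[M]$ with
$\tau=\delta(2+V)^{-2}$, where $\delta=\delta(n)\in(0,1)$ is small. We
may assume that $3\tau\le s:=\frac1{20}$ and that the distance in c)
is less than $\frac14$. Compactly supported integral currents compute
the singular homology of $U$ \cite{FF}, so $[P]\ne0$ in $H_n(U;\Z)$.

By b), $K=\spt P$ is covered by $N$ closed balls of radius $s$, with
$$
\log4N\le C\log\frac{2+V}{\delta}.
$$
Let $\Psi:\mathcal N\to\ell^\infty_D$ be affine on simplices and send
the vertices to the centers. Since balls are convex, the image of
$\Psi$ lies within distance $3s$ of $K$, hence in $U$. For the same
reason, if $\Phi$ is admissible, the linear homotopy from
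$\Psi\circ\Phi$ to the inclusion of $K$ stays in $U$. Therefore
$\Phi_*[P]\ne0$, and Proposition \ref{random} applies with $J=1$. Let
$F:\ell^\infty_D\to\R^{n+1}$ be the resulting map.

The integer-valued function $w_{F\circ\iota}-w_{F,P}$ is the
multiplicity of $F_\#S$, because both define compactly supported
currents of top dimension with the same boundary. By a), it vanishes
outside a set of measure at most $2\tau V$. Hence
$$
W(F\circ\iota)\ge\big|\{w_{F\circ\iota}\ne0\}\big|
\ge c\Big(\log\frac{2+V}{\delta}\Big)^{-n-1}-\frac{2\delta}{2+V}.
$$
Since $(2+V)/\delta\ge2/\delta$, we can fix $\delta$ so that, for all
$V$, the last term is at most half of the preceding one. Thus
$W(F\circ\iota)\ge c\log^{-n-1}(2+V)$, and Theorem \ref{thm-general}
gives \eqref{ineq-fill}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-hyp}]
Orient $\Sigma$ as the boundary of $\Omega$. The inclusion
$F:\Sigma\to\R^{n+1}$ is $1$-Lipschitz, and $w_F$ is the indicator
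function of $\Omega$. Theorem \ref{thm-general} gives
$\lambda_{k,p}(\Sigma)\le C(|\Sigma|/|\Omega|)^2k^{2/n}$, which is
\eqref{ineq-hyp}.
\end{proof}

\begin{exa}\label{tube}
Let $n\ge3$ and $1\le p\le n-2$. There are domains
$\Omega_L\subset\R^{n+1}$ with connected smooth boundaries $\Sigma_L$
such that $I(\Omega_L)\to\infty$ as $L\to\infty$ and
$$
\lambda_{1,p}(\Sigma_L)|\Sigma_L|^{2/n}\ge c\,I(\Omega_L)^{2+2/n}.
$$
\end{exa}

As in \cite{GP}, we use a long cylinder. Let $\Omega_L$ be the tube of
radius one about a circle of radius $L\ge2$. Then
$|\Sigma_L|/|\Omega_L|=n$ and $I(\Omega_L)$ is proportional to
$L^{1/(n+1)}$. So we only need $\lambda_{1,p}(\Sigma_L)\ge c$.

The hypersurface $\Sigma_L$ is $2$-bi-Lipschitz to the product of the
unit sphere $\bbS^{n-1}$ with a circle of radius $L$. Such a change of
metric changes $\lambda_{1,p}$ by a bounded factor \cite{Do}, so we
may work on the product and separate variables. If the spherical
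factor of an eigenform is not harmonic, its eigenvalue is at least
$c$. If it is harmonic, it has degree $0$ or $n-1$. In degree
$1\le p\le n-2$, this leaves only the forms $f(\theta)\,d\theta$
coming from the circle. These are closed, hence orthogonal to the
coexact forms, and the bound follows.

\section{Proof of Lemmas \ref{osc} and \ref{thin}}\label{sec-lemmas}

\begin{proof}[Proof of Lemma \ref{osc}]
By scaling, we may assume that $Q$ has side one. Write $a=a(Q)$. For
each $i$, the linear form $\nabla f\mapsto\int w\,\partial_if$ has norm
at most $a$ on a subspace of $C_0(5Q;\R^m)$. By the Hahn--Banach and
Riesz theorems, there are signed measures $\nu_{ij}$ on $5Q$, of total
variation at most $a$, such that
$$
\partial_iw=\sum_j\partial_j\nu_{ij}\quad\text{in }5Q .
$$
Extend them by zero. For small $\varepsilon$, the mollifications
$w^\varepsilon$ and $\nu_{ij}^\varepsilon$ satisfy the same equations
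in $4Q$. Let $\Gamma$ be the fundamental solution of
$\sum_i\partial_i^2$ on $\R^m$, and set
$$
u=\sum_{i,j}\partial_i\partial_j(\Gamma*\nu_{ij}^\varepsilon),\qquad
h=w^\varepsilon-u .
$$
The Calder\'on--Zygmund weak type $(1,1)$ inequality
\cite[Chapter II]{St} gives $|\{|u|>s\}|\le Ca/s$ for all $s>0$.

The function $h$ is harmonic in $4Q$. Fix a smooth radial function
$\varphi$ of integral one, supported in the ball of radius $\frac14$.
By the mean value property, on $3Q$,
$$
\partial_ih=\varphi*\partial_ih
=\sum_j(\partial_j\varphi)*\nu_{ij}^\varepsilon
-\sum_{j,l}\big(\partial_i\partial_j\partial_l(\Gamma*\varphi)\big)
*\nu_{jl}^\varepsilon .
$$
The kernels on the right are bounded. So there are a number
$h_\varepsilon$ and a constant $C'=C'(n)$ with
$|h-h_\varepsilon|\le C'a$ on $3Q$. It follows that
$$
\big|\{y\in3Q:|w^\varepsilon(y)-h_\varepsilon|>s\}\big|\le Ca/s .
$$
Indeed, for $s\ge2C'a$ this set is contained in $\{|u|>s/2\}$, and for
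smaller $s$ it is enough to use $|3Q|=3^m$.

As $w^\varepsilon\to w$ in $L^1$, this inequality shows that the
numbers $h_\varepsilon$ stay bounded. Along a subsequence,
$h_\varepsilon\to w_Q$ and $w^\varepsilon\to w$ almost everywhere.
Fatou's lemma completes the proof.
\end{proof}

For Lemma \ref{thin}, we use the compactness and deformation theorems
for integral currents \cite{FF}, the lower semicontinuity of the mass
\cite{AK}, and the following two facts.
\begin{itemize}
\item \emph{Slicing} \cite{AK}. Let $Z$ be an integral current and let
$u$ be $1$-Lipschitz. For almost every $t$, the current
$Z_t=Z\res\{u\le t\}$ is integral, and
$\partial Z_t-(\partial Z)\res\{u\le t\}$ has mass at most
$\frac d{dt}\M(Z_t)$.
\item \emph{Isoperimetric inequality} \cite{Gr,We}. For $l\ge1$, every
integral $l$-cycle $Z$ in a Banach space bounds an integral current of
mass at most $C_l\M(Z)^{(l+1)/l}$, where $C_l$ depends only on $l$.
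\end{itemize}

\begin{proof}[Proof of Lemma \ref{thin}]
Fix a closed cube containing $\spt T$. It is a $1$-Lipschitz retract
of $\ell^\infty_D$, so the isoperimetric inequality holds inside it.
Among the integral $(n+1)$-currents supported in this cube, choose a
minimizer $S_0$ of
$$
S\longmapsto\M(T-\partial S)+\tau^{-1}\M(S),
$$
and set $Z=T-\partial S_0$. Comparison with $S=0$ gives $\M(Z)\le V$
and $\M(S_0)\le\tau V$.

\medskip
\noindent\textbf{Step 1}\\
Let $x\in\spt Z$, let $Z_t$ be the restriction of $Z$ to the closed
ball of radius $t$ about $x$, and set $f(t)=\M(Z_t)>0$. We show that
$f(\tau)\ge c\tau^n$.

For almost every $t$, there is an integral current $R$ with
$\partial R=\partial Z_t$ and $\M(R)\le Cf'(t)^{n/(n-1)}$. Suppose
that $\M(R)\le f(t)/2$ for one such $t\le\tau$. Then
$Z_t-R=\partial S'$ with $\M(S')\le Cf(t)^{(n+1)/n}$. Comparing $S_0$
with $S_0+S'$, we find
$$
f(t)/2\le C\tau^{-1}f(t)^{(n+1)/n},
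$$
so $f(\tau)\ge f(t)\ge c\tau^n$. Otherwise, $(f^{1/n})'\ge c$ almost
everywhere in $(0,\tau)$. Since $f$ is nondecreasing, the same
conclusion follows by integration.

A maximal family of disjoint closed balls of radius $\tau$ centered in
$\spt Z$ thus has at most $CV/\tau^n$ members. The concentric balls of
radius $2\tau$ cover $\spt Z$.

\medskip
\noindent\textbf{Step 2}\\
Let $u$ be the distance to $\spt T$. For $t>0$, set
$S^t=S_0\res\{u>t\}$ and $h(t)=\M(S^t)$. We show that $h(t)=0$ for
$t\ge C(\tau V)^{1/(n+1)}$.

For almost every $t>0$, slicing gives
$$
\partial S^t=-Z\res\{u>t\}+R_t,\qquad\M(R_t)\le-h'(t).
$$
Comparing $S_0$ with $S_0-S^t$ yields $\M(Z\res\{u>t\})\le-h'(t)$, so
$\M(\partial S^t)\le-2h'(t)$. Next, replace $S^t$ in $S_0$ by an
isoperimetric filling of its boundary. This leaves $Z$ unchanged, and
minimality gives
$$
h(t)\le C\big(-h'(t)\big)^{(n+1)/n}.
$$
Hence $(h^{1/(n+1)})'\le-c$ almost everywhere on the set where $h>0$.
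As $h$ is nonincreasing and at most $\tau V$, the claim follows. So
$\spt S_0$, and with it $\spt Z$, lies within distance
$C(\tau V)^{1/(n+1)}$ of $\spt T$.

\medskip
\noindent\textbf{Step 3}\\
Apply the deformation theorem to the cycle $Z$ with a sufficiently
fine grid. It gives $Z=P+\partial S_1$, where $P$ is an integral
polyhedral cycle, $\M(S_1)\le\tau V$, and the supports of $P$ and
$S_1$ lie within distance $\tau$ of $\spt Z$. Then $P$ and
$S=S_0+S_1$ satisfy a), b) and c).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} W. K. Allard, \emph{An integrality theorem and a
regularity theorem for surfaces whose first variation with respect to
a parametric elliptic integrand is controlled}, Proc. Sympos. Pure
Math. 44 (1986), 1--28.

\bibitem{AK} L. Ambrosio and B. Kirchheim, \emph{Currents in metric
spaces}, Acta Math. 185 (2000), 1--80.

\bibitem{Be} M. Berger, \emph{Une in\'egalit\'e universelle pour la
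premi\`ere valeur propre du laplacien}, Bull. Soc. Math. France 107
(1979), 3--9.

\bibitem{BM} A. Bhattacharya and S. Maity, \emph{Eigenvalue estimates
of the Hodge Laplacian under lower Ricci curvature bound}, preprint.

\bibitem{BNS} N. Buchbinder, J. Naor and R. Schwartz, \emph{Simplex
partitioning via exponential clocks and the multiway cut problem},
Proceedings of STOC 2013.

\bibitem{Ch} I. Chavel, \emph{On A. Hurwitz' method in isoperimetric
inequalities}, Proc. Amer. Math. Soc. 71 (1978), 275--279.

\bibitem{CD} B. Colbois and J. Dodziuk, \emph{Riemannian metrics with
large $\lambda_1$}, Proc. Amer. Math. Soc. 122 (1994), 905--906.

\bibitem{CEG} B. Colbois, A. El Soufi and A. Girouard,
\emph{Isoperimetric control of the spectrum of a compact
hypersurface}, J. Reine Angew. Math. 683 (2013), 49--65.

\bibitem{Cr} C. B. Croke, \emph{Some isoperimetric inequalities and
eigenvalue estimates}, Ann. Sci. \'Ecole Norm. Sup. (4) 13 (1980),
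419--435.

\bibitem{Do} J. Dodziuk, \emph{Eigenvalues of the Laplacian on forms},
Proc. Amer. Math. Soc. 85 (1982), 437--443.

\bibitem{FF} H. Federer and W. H. Fleming, \emph{Normal and integral
currents}, Ann. of Math. (2) 72 (1960), 458--520.

\bibitem{GP} G. Gentile and V. Pagliara, \emph{Riemannian metrics with
large first eigenvalue on forms of degree $p$}, Proc. Amer. Math. Soc.
123 (1995), 3855--3858.

\bibitem{Gr} M. Gromov, \emph{Filling Riemannian manifolds}, J.
Differential Geom. 18 (1983), 1--147.

\bibitem{Al26} \emph{Hodge Laplacians on Alexandrov spaces}, preprint,
arXiv:2612.30985 (2026).

\bibitem{Ko} G. Kokarev, \emph{Berger inequality for Riemannian
manifolds with an upper sectional curvature bound}, Int. Math. Res.
Not. (2022).

\bibitem{Lo} J. Lott, \emph{Eigenvalue estimates and differential form
Laplacians on Alexandrov spaces}, Math. Ann. 371 (2018), 1737--1767.

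\bibitem{Ma} T. Mantuano, \emph{Discretization of Riemannian manifolds
applied to the Hodge Laplacian}, Amer. J. Math. 130 (2008),
1477--1508.

\bibitem{MPX} G. L. Miller, R. Peng and S. C. Xu, \emph{Parallel graph
decompositions using random shifts}, Proceedings of SPAA 2013.

\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean functions},
Cambridge University Press, 2014.

\bibitem{Re} R. C. Reilly, \emph{On the first eigenvalue of the
Laplacian for compact submanifolds of Euclidean space}, Comment. Math.
Helv. 52 (1977), 525--533.

\bibitem{Sa} A. Savo, \emph{On the first Hodge eigenvalue of isometric
immersions}, Proc. Amer. Math. Soc. 133 (2005), 587--594.

\bibitem{St} E. M. Stein, \emph{Singular integrals and
differentiability properties of functions}, Princeton University
Press, 1970.

\bibitem{We} S. Wenger, \emph{Isoperimetric inequalities of Euclidean
type in metric spaces}, Geom. Funct. Anal. 15 (2005), 534--554.

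\bibitem{We2} S. Wenger, \emph{Compactness for manifolds and integral
currents with bounded diameter and volume}, Calc. Var. Partial
Differential Equations 40 (2011), 423--448.

\end{thebibliography}

\end{document}
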